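\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Gr}{\operatorname{Gr}}
\begin{document}

\title{The Spaces of Surfaces of Odd Degree\\ and of Plane Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The moduli space of hypersurfaces of degree $d$ in $\PP^n$ is stably rational when $d$ is prime to $n+1$. We prove three results about its rationality. First, we give a criterion for rationality in terms of a point or hyperplane attached symmetrically to a finite set of points. Second, we show that the moduli space of surfaces in $\PP^3$ is rational in every odd degree; this is new already for quintics. Third, we show that the moduli space of plane curves is rational in every degree prime to $3$, except possibly $8$. This settles eight of the fifteen degrees left open by B\"ohning, Graf von Bothmer, and Kr\"oker.
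\end{abstract}

\section{Introduction and Notation}

\noindent A hypersurface of degree $d$ in $\PP^n$ is the zero set of a form of degree $d$ in $n+1$ variables. We work over $\CC$, fix a vector space $E$ of dimension $n+1$, and write $S^d$ for its $d$th symmetric power. Hypersurfaces are then the points of $\PP(S^d)$. The group $G=\PGL(E)$ acts on this space, and we denote the quotient by $\HH_d^n$. Replacing $S^d$ by its dual does not change the quotient.

\medskip Only birational types will matter. Thus $X/\Gamma$ is any variety with function field $\CC(X)^\Gamma$, and $\sim$ denotes birational equivalence. We write $x_1,\ldots,x_{n+1}$ for a basis of $E$, and $\partial_j$ for the partial derivatives. The determinant of $n+1$ vectors is written in square brackets, with $[123]$ short for $[l_1l_2l_3]$.

\medskip Whether $\HH_d^n$ is rational is a classical problem, surveyed in \cite{Boh}. It is stably rational when $d$ is prime to $n+1$; see \cite{LS} for a version over any field. It is rational for $n=1$, by Katsylo and Bogomolov \cite{BK}. For plane curves, work of Shepherd-Barron \cite{SB88}, Katsylo \cite{Kat89,Kat96}, and B\"ohning and Graf von Bothmer \cite{BvB} culminated in the computer-assisted theorem of \cite{BBK}. It says that $\HH_d^2$ is rational except possibly for
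$$d=6,\ 7,\ 8,\ 11,\ 12,\ 14,\ 15,\ 16,\ 18,\ 20,\ 23,\ 24,\ 26,\ 32,\ 48.$$
For surfaces, the only cases we know of in the literature have $d\leq3$. The authors of \cite{BvB} suggest that surfaces of large degree may be tractable, and leave small degrees without a guess.

\medskip Our starting point is Levy's proof \cite{Levy} that the moduli space of rational maps on $\PP^1$ is rational. He sends a map to its fixed points and observes that prescribing them is a linear condition on the coefficients. This leaves a small quotient to understand, which he treats with configurations of points and Noether's problem. We follow the same plan for hypersurfaces, which have no fixed points, so the task is to find a substitute. In most degrees it is a single point or hyperplane. For a quintic surface it is a quadratic self-map of $\PP^3$, and for a plane septic it is a pair of frames with an action of $S_5$.

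\medskip In section $2$ we set up two kinds of linear fibration. The first is a variant of the method of covariants of \cite{SB88,BvB}, with target $\PP^n$ in place of a space of curves. The second is the double bundle method of \cite{BK,Kat89,BBK}. Both methods require a nondegeneracy condition, which in \cite{BvB,BBK} is checked by machine. We check it by hand, using the geometry of five or seven points in the first case and one-parameter subgroups in the second.

\medskip In section $3$ we prove that $\HH_d^3$ is rational for every odd $d$. In section $4$ we prove that $\HH_d^2$ is rational for $d=7$ and for every $d\geq11$ prime to $3$. The degrees $7$, $11$, $14$, $16$, $20$, $23$, $26$, and $32$ are new.

\medskip For surfaces this is the whole range in which $d$ is prime to $n+1$. For curves we fall short of that range by one case, the octics. We prove nothing about surfaces of even degree, or about curves of degree $6$, $12$, $15$, $18$, $24$, or $48$.

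\section{Linear Fibrations}

\noindent We use two standard facts, both explained in \cite{CTS}. The first is the no-name lemma.

\begin{lem}\label{noname}
Let a linear algebraic group $\Gamma$ act generically freely on an irreducible variety $B$, and let $\cF$ be a $\Gamma$-linearized vector bundle of rank $r$ on $B$. Then $\cF$ has a basis of invariant sections over a dense open set. In particular, $\cF/\Gamma\sim B/\Gamma\times\Aff^r$ and $\PP(\cF)/\Gamma\sim B/\Gamma\times\PP^{r-1}$.
\end{lem}

\noindent The second is that $\SL(E)$ and the affine group $\CC^n\rtimes\GL(n)$ are special. If one of them, say $\Gamma$, acts generically freely on $B$, then $B\dashrightarrow B/\Gamma$ has a rational section, and $B\sim\Gamma\times B/\Gamma$.

\medskip Let $E'$ be either $E$ or $E^*$. By a \emph{concomitant of degree $d$ in $e$ points} we mean a nonzero $\SL(E)$-equivariant polynomial map $\Phi:E^e\to E'$ that is symmetric in its arguments $l_1,\ldots,l_e$ and homogeneous of degree $d$ in each. Its \emph{order} is its order of vanishing along the locus where $l_1$ and $l_2$ are proportional. For general $l_1,\ldots,l_{e-1}$, let $\Sigma(\Phi)\subset\PP(E')$ be the closure of the image of
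$$f:x\mapsto[\Phi(l_1,\ldots,l_{e-1},x)].$$

\begin{thm}\label{criterion}
Let $n\in\{2,3\}$, $d\geq7$, and $e\geq n+1$. Let $\Phi$ be a concomitant of degree $d$ in $e$ points, of order at least $3$. Suppose that one of the following holds:
\begin{enumerate}
\item $\Sigma(\Phi)=\PP(E')$;
\item $\Sigma(\Phi)$ is a hypersurface of degree at least $2$, and either $E'=E^*$ or $n=2$.
\end{enumerate}
Then $\HH_d^n$ is rational.
\end{thm}

\begin{proof}
Put $V=S^d$. There is a unique symmetric multilinear map $\tilde\phi:V^e\to E'$ with $\tilde\phi(l_1^d,\ldots,l_e^d)=\Phi(l_1,\ldots,l_e)$. Let $\phi(v)=\tilde\phi(v,\ldots,v)$.

\medskip For nonzero $x\in E$, let $L=x^{d-1}E$. Differentiate $\Phi$ once in each of its first two arguments at $l_1=l_2=x$. As the order is at least $3$, we find that $\tilde\phi$ vanishes whenever two arguments lie in $L$. Hence
$$\phi(v+l)=\phi(v)+\Lambda_v(l)\qquad(l\in L),$$
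where $\Lambda_v:L\to E'$ is linear and depends only on $v$ modulo $L$.

\begin{lem}\label{nondeg}
There are a nonzero $x\in E$ and a line $o\subset E'$, with $o=\CC x$ if $E'=E$ and $o\subset x^\perp$ if $E'=E^*$, such that for general $v$
$$\Lambda_v(L)+o=E'\qquad\text{and}\qquad\Lambda_v(L)+\CC\phi(v)=E'.$$
\end{lem}

\begin{proof}
Both conditions are open, so it suffices to satisfy each for one $v$. Take $l_1,\ldots,l_{e-1},x$ general and let $v_0=l_1^d+\cdots+l_{e-1}^d$. Terms with a repeated $l_i$ vanish, so $T=\Lambda_{v_0}(L)$ is the image of the differential of $\Phi(l_1,\ldots,l_{e-1},\cdot)$ at $x$. That is, $T$ is the affine tangent space to $\Sigma(\Phi)$ at $f(x)$. In case 1 we have $T=E'$ and are done. In case 2, $T$ is a hyperplane.

\medskip Suppose $E'=E^*$. If $\Phi(l_1,\ldots,l_e)$ always vanished on $l_e$, then by symmetry it would vanish on every $l_i$, and so be zero. Thus $f(x)$ lies in $T$ but not in $x^\perp$, and we can choose $o\subset x^\perp$ outside $T$.

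\medskip Suppose $E'=E$ and $n=2$. Consider the pairs $(p,y)$ with $p$ a smooth point of $\Sigma(\Phi)$ and $y$ on the tangent line at $p$. They form an irreducible surface, whose degree over the $y$-plane is the class of the curve and so is at least $2$. If a general $x$ lay in $T$, then $x\mapsto(f(x),x)$ would be a rational section, which is impossible. So $x\notin T$. This gives the first condition in both cases.

\medskip For the second, choose $y$ with $\Phi(l_1,\ldots,l_{e-1},y)\notin T$, which is possible as $\Sigma(\Phi)$ lies in no hyperplane. For $v=v_0+ty^d$ we have $\phi(v)=e!\,t\,\Phi(l_1,\ldots,l_{e-1},y)$. The condition therefore holds for small $t\neq0$.
\end{proof}

Let $P\subset G$ be the stabilizer of $o$. It is an affine group of dimension $n(n+1)$. Let $Y\subset\PP(V)$ be the set where $\phi$ is nonzero and lies in $o$. The open set $\phi\neq0$ is a homogeneous fibration over $G/P$ with fiber $Y$. So $Y$ is irreducible and $\HH_d^n\sim Y/P$.

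\medskip By the first condition of Lemma~\ref{nondeg}, the equations $\phi\in o$ cut out an affine line in a general coset $v+L$. The map $\phi$ is not identically zero on this line. Otherwise $\phi(v)\in\Lambda_v(L)$, so $\Lambda_v$ would be bijective by the second condition, and $\phi$ would have only one zero in the coset. Thus $Y$ is birationally an $\Aff^1$-bundle over $\PP(V/L)$.

\medskip Let $F\subset E$ be the line $o$ if $E'=E$, and the hyperplane annihilated by $o$ if $E'=E^*$. In either case $x\in F$. The subspace $V'=F^4\cdot S^{d-4}$ is $P$-stable and contains $L$. Put $B=\PP(V/V')$.

\begin{lem}
The group $P$ acts generically freely on $B$.
\end{lem}

\begin{proof}
Let $g\in P$ fix a general point of $B$. Suppose first that $F=\CC x$, and write the point as $v_0+xv_1+\cdots$, with the $v_i$ forms in complementary variables $y_j$. The general form $v_0$ has no projective automorphisms. After scaling, then, $g(y_j)=y_j+b_jx$ and $g(x)=ax$. Comparing coefficients of $x$ gives $av_1+\sum b_j\,\partial v_0/\partial y_j=v_1$. These forms are linearly independent, so $a=1$ and $b_j=0$.

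\medskip Suppose next that $F$ is a hyperplane. There is a complementary variable $z$, unique up to scalar, for which the point is $z^d+z^{d-2}v_2+z^{d-3}v_3$ with $v_i\in S^iF$. After scaling, $g$ fixes $z$, $v_2$, and $v_3$. If $\dim F=2$, write $v_2=y_1y_2$. The maps $(y_1,y_2)\mapsto(ty_1,t^{-1}y_2)$ and $(ty_2,t^{-1}y_1)$, other than the identity, do not fix a general cubic. If $\dim F=3$, then $g$ fixes the contraction of $v_3$ with the inverse of $v_2$, and we apply the binary case to the orthogonal plane.
\end{proof}

Let $Z\subset B$ be the image of a rational section of $B\dashrightarrow B/P$. Then $Z\times P\sim B$, so $Z\times\Aff^{n(n+1)}$ is rational. The quotient $Y/P$ is birational to the part of $Y$ above $Z$. Over $B$ we have $Y\sim B\times\Aff^k$ with $k=\dim V'-n$. Replacing $Z$ by a general translate under $P$, we obtain $\HH_d^n\sim Z\times\Aff^k$. Finally, $V'$ contains $x^4S^{d-4}$ and $d\geq7$. So $k\geq8$ if $n=2$ and $k\geq17$ if $n=3$, and in both cases $k\geq n(n+1)$.
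\end{proof}

\medskip Our second fibration comes from a matrix with one more column than it has rows.

\begin{prop}\label{kernel}
Let $\mu:U\times W\to V^*$ be an equivariant bilinear map of representations, with $\dim U=\dim W+1$. Suppose that
$$\dim\{(u,w):w\neq0,\ \mu(u,w)=0\}\leq\dim W.$$
Then $V$ is equivariantly birational to the vector bundle $\cF$ of rank $\dim V-\dim W$, over an open subset of $\PP(U)$, whose fiber at $u$ is the annihilator of $\mu(u,W)$.
\end{prop}

\begin{proof}
Let $I\subset V\times U$ consist of the pairs for which $v$ annihilates $\mu(u,W)$. It is cut out by $\dim W$ equations, so each of its components has dimension at least $\dim V+1$. Let $U_i$ be the set of $u$ for which $\mu(u,\cdot)$ has kernel of dimension $i$. For $i\geq1$ the hypothesis gives $\dim U_i+i\leq\dim W$. The part of $I$ above $U_i$ then has dimension
$$\dim U_i+\dim V-\dim W+i\leq\dim V.$$
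Therefore $I$ is the closure of the vector bundle above $U_0$, and is irreducible of dimension $\dim V+1$. Its fibers over $V$ are nonzero linear subspaces of $U$, so the general one is a line. This line defines the inverse of the projection $\cF\to V$.
\end{proof}

\medskip We will verify the hypothesis by degeneration. Let $\cD$ be a $\GL(E)$-stable space of linear maps $S^a\to S^d$, and call the dimension of the kernel of a map its \emph{nullity}.

\begin{lem}\label{nullity}
Let $M\subset\cD$ be a subspace, and let $\nu$ be the largest nullity of a nonzero element of $M$.
\begin{enumerate}
\item For $c>\nu$, the maps of nullity at least $c$ have codimension at least $\dim M$ in $\cD$.
\item If $M$ is stable under a torus in $\GL(E)$, then $\nu$ is attained at a weight vector. If $M$ is stable under $\GL(E)$, it is attained at a highest weight vector.
\end{enumerate}
\end{lem}

\begin{proof}
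The maps of nullity at least $c$ form a closed $\GL(E)$-stable cone. In part 1 this cone meets $M$ only at the origin. Part 2 is Borel's fixed point theorem, applied to the locus of nullity $\nu$ in $\PP(M)$.
\end{proof}

\section{Rationality of $\HH_d^3$}

\noindent In this section $\dim E=4$. From degree $7$ on, our concomitants come from the fact that the quadrics through seven general points pass through an eighth. Quintics need Proposition~\ref{kernel}.

\begin{thm}\label{surfaces}
The space $\HH_d^3$ is rational for every odd $d$.
\end{thm}

\begin{proof}
The case $d=1$ is trivial, and $d=3$ is due to Clebsch and Salmon (see \cite{Dol}).

\medskip We recall the Geiser involution of $\PP^3$ \cite{DO}. Let $X$ be the blow-up of $\PP(E)$ at six general points $l_1,\ldots,l_6$, with hyperplane class $H$ and exceptional divisors $R_i$. The class $A=2H-\sum R_i$ defines a morphism $X\to\PP^3$ of degree $2$. It contracts only the fifteen lines joining two of the points and the twisted cubic through all six. Its covering involution $\iota$ is therefore an isomorphism in codimension one, and $D+\iota^*D=(D\cdot A^2)A$ for every divisor class $D$. In particular,
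\begin{equation}\label{geiser}
\iota^*H=7H-4\sum R_i,\qquad\iota^*R_1=2H-2R_1-\sum_{i>1}R_i.
\end{equation}
The point $\iota(l_7)$ is the eighth base point of the net of quadrics through $l_1,\ldots,l_7$.

\begin{lem}\label{seven}
There is a concomitant $\Phi_7:E^7\to E$ of degree $7$ and order $4$, with $\Sigma(\Phi_7)=\PP(E)$.
\end{lem}

\begin{proof}
Write the eighth point as a vector $\Phi_7$ of polynomials in $l_1,\ldots,l_7$ without common factor. Such a vector is unique up to a constant. It is therefore multihomogeneous and $\SL(E)$-equivariant, and $S_7$ acts on it through a character. By \eqref{geiser}, it has degree $7$ in $l_7$ and vanishes to order exactly $4$ at $l_7=l_1$. The transposition of $l_1$ and $l_7$ multiplies its leading term along the diagonal by $(-1)^4$, so the character is trivial. The map $f$ is $\iota$, which is birational.
\end{proof}

\begin{lem}\label{nine}
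There is a concomitant $\Psi_9:E^7\to E^*$ of degree $9$ and order at least $4$, such that $\Sigma(\Psi_9)$ has dimension at least $2$ and lies in no plane.
\end{lem}

\begin{proof}
Consider the quadratic form
$$r(y)=\sum_{\sigma\in S_7}[l_{\sigma1}l_{\sigma2}l_{\sigma3}l_{\sigma4}]^2\,[l_{\sigma5}l_{\sigma6}l_{\sigma7}\,y]^2.$$
It is symmetric in the $l_i$ and has degree $2$ in each. Denote its polar form by $r$ as well, and let $\Psi_9=r(\Phi_7,\cdot)$.

\medskip Let $r_1$ be the value of $r$ at $l_7=l_1$. Its nonzero terms are those with one copy of $l_1$ in each bracket. For general real points, $r_1$ is thus a positive combination of squares of the planes spanned by $l_1$ and two other points. So its kernel is $\CC l_1$, and the same follows for general complex points.

\medskip Consequently $y\mapsto r_1(y,\cdot)$ is the projection from $l_1$, followed by an isomorphism onto the plane $l_1^\perp\subset\PP(E^*)$. By \eqref{geiser}, $\iota(R_1)$ is an irreducible quadric cone with vertex $l_1$. Hence $f$ maps $R_1$ onto a smooth conic spanning $l_1^\perp$. In the same way it maps $R_2$ onto a smooth conic spanning $l_2^\perp$. The irreducible variety $\Sigma(\Psi_9)$ contains both conics, and the lemma follows.
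\end{proof}

\begin{lem}\label{toeplitz}
There is a nonzero $\SL(E)$-invariant polynomial $I_4$ on $E^7$ that is symmetric and of degree $4$ in each argument.
\end{lem}

\begin{proof}
We use Toeplitz's invariant \cite{Toe} of three quadrics $A_1,A_2,A_3$, the Pfaffian of
$$\begin{pmatrix}0&A_3&-A_2\\-A_3&0&A_1\\A_2&-A_1&0\end{pmatrix}.$$
When $A_1$ is the identity, this matrix is invertible if and only if $A_2A_3-A_3A_2$ is, which holds in general. The Pfaffian is invariant under $\SL(E)\times\SL(3)$ and has degree $6$. It is therefore a quadratic form in $A_1\wedge A_2\wedge A_3\in\Lambda^3(S^2)^*\cong\Lambda^7S^2$. Evaluate it at $l_1^2\wedge\cdots\wedge l_7^2$. The result is nonzero, since a general net is the net through seven of its base points.
\end{proof}

Multiplying a concomitant by $I_4$ does not change $\Sigma$ or lower the order. Theorem~\ref{criterion} therefore applies to $I_4^j\Phi_7$ and $I_4^j\Psi_9$, which between them have every odd degree $d\geq7$.

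\medskip It remains to treat $d=5$. Let $\cD\subset S^2\otimes E^*$ be the space of divergence-free quadratic vector fields. It is irreducible of dimension $36$, and its elements map $S^4$, of dimension $35$, to $S^5$.

\begin{lem}\label{codim}
A nonzero field in $\cD$ has nullity at most $15$. For $1\leq c\leq15$, the fields of nullity at least $c$ have codimension at least $c+1$.
\end{lem}

\begin{proof}
The highest weight vector $x_1^2\partial_4$ has nullity $15$, which proves the first claim.

\medskip For $\Theta=\sum a_jx_j\partial_j$, the field $x_i\Theta$ is divergence-free if and only if $a_i+\sum a_j=0$. Let $\mathfrak t_i$ be the three-dimensional space of such $\Theta$. The exponents of quartic monomials are the lattice points of a simplex in the affine space $\sum m_j=4$. The nullity of $x_i\Theta$ is the number of these lattice points on the plane $\sum a_jm_j=0$. As $\Theta$ ranges over $\mathfrak t_i\setminus0$, we obtain all the planes through the point $p_i$ whose $i$th coordinate is $8/5$ and whose other coordinates are $4/5$. No coordinate of $p_i$ is an integer.

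\medskip We construct four subspaces. The first three are stable under the one-parameter subgroup giving $x_j$ weight $j$, and we use Lemma~\ref{nullity} each time.

\medskip\textit{Dimension $4$, nullity $0$.} Take the span of one general element of each $x_i\mathfrak t_i$. A general plane through $p_i$ contains no lattice point.

\medskip\textit{Dimension $8$, nullity at most $3$.} Take a general two-dimensional subspace of each $x_i\mathfrak t_i$. This is the pencil of planes containing a general line through $p_i$, so the lattice points on any one of them are collinear with $p_i$. A line containing four lattice points of the simplex is parallel to an edge. Two coordinates are then constant integers along it, so it misses $p_i$.

\medskip\textit{Dimension $10$, nullity at most $5$.} To the previous space, whose weights are $1,2,3,4$, add
$$x_1(x_1\partial_2+x_2\partial_3+x_3\partial_4)\quad\text{and}\quad x_4(x_4\partial_3+x_3\partial_2+x_2\partial_1),$$
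of weights $0$ and $5$. The linear fields here are regular nilpotents. Their nullity is the number of irreducible $\SL(2)$-summands of $S^4(S^3\CC^2)$, which is $5$.

\medskip\textit{Dimension $16$, nullity at most $9$.} Take all of $\bigoplus x_i\mathfrak t_i$, together with $x_1N$, $x_2N$, $x_1N'$, $x_4N'$, where
$$N=x_2\partial_3+x_3\partial_4,\qquad N'=x_4\partial_3+x_3\partial_2.$$
Give the variables the weights $10,1,0,-1$. The eight summands have the distinct weights $10,1,0,-1,11,2,9,-2$. The nullity of $N$ and of $N'$ is the number of summands of $S^4(S^2\CC^2\oplus\CC)$, which is $9$.

\medskip Now let $\Theta\in\mathfrak t_i$ be nonzero. If three of the $a_j$ are equal, the plane is parallel to a face and passes through $p_i$, so the nullity is $0$. Otherwise we may renumber so that $a_1\neq a_2$ and $a_3\neq a_4$. Put $N''=x_1\partial_2+x_3\partial_4$. For $t\neq0$ the field $t\Theta+N''$ is conjugate to $t\Theta$. So the nullity of $\Theta$ is at most that of $N''$. This is the number of summands of $S^4(\CC^2\oplus\CC^2)$, again $9$.

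\medskip The four subspaces prove the second claim for $c\leq3$, for $4\leq c\leq5$, for $6\leq c\leq9$, and for $10\leq c\leq15$, respectively.
\end{proof}

\begin{lem}\label{free}
The group $G$ acts generically freely on $\PP(\cD)$.
\end{lem}

\begin{proof}
A field $D$ defines a quadratic self-map of $\PP^3$. Call $p$ fixed if $D(p)\in\CC p$. In an affine chart around a fixed point, $D$ induces a vector field vanishing there. The eigenvalues of its linear part are well defined up to a common factor, and we call them the type of $p$. For $D=\sum x_i\Theta_i$ with $\Theta_i\in\mathfrak t_i$, the four coordinate points are fixed. The eigenvalues at the $i$th are the differences $a_j-a_i$ of the coefficients of $\Theta_i$, and these can be prescribed freely.

\medskip The triples $(D,p,p')$, with $p\neq p'$ both fixed, form a vector bundle of rank $30$ over the space of pairs of points. This is an irreducible variety of dimension $36$. The example shows that $p$ and $p'$ have different types on a dense open subset. Its complement cannot dominate $\cD$. So the fixed points of a general $D$ have distinct types, and any $g\in G$ fixing $[D]$ fixes each of them.

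\medskip Take such a $D$ close to a general example of the above form. It has four linearly independent fixed points near the coordinate points, and we use them as new coordinate points. Then $g$ is diagonal, and the component of $D$ in each $x_i\mathfrak t_i$ is nonzero. That component is multiplied by the $i$th entry of $g$, so $g$ is scalar. Thus the stabilizer is trivial on a Zariski dense set, and hence on a dense open set.
\end{proof}

By Lemma~\ref{codim}, the pairs $(D,w)$ with $w\neq0$ and $Dw=0$ have dimension at most $35$; this includes those with $D=0$. Apply Proposition~\ref{kernel} with $U=\cD$, $W=S^4$, and $V=(S^5)^*$. We find that $V$ is birational to a bundle $\cF$ of rank $21$ over $B=\PP(\cD)$. A scalar $\zeta\in\SL(E)$ acts on $\cF$ by $\zeta^{-1}$ and on $\cO(-1)$ by $\zeta$. So $\cF\otimes\cO(-1)$ is $G$-linearized, and Lemmas~\ref{noname} and~\ref{free} give
$$\HH_5^3\sim B/G\times\PP^{20}.$$
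On the other hand, $\SL(E)$ acts generically freely on $\cD$, and $\cD/\SL(E)\sim\cO(-4)/G\sim B/G\times\Aff^1$. As $\SL(E)$ is special and rational, $B/G\times\Aff^{16}\sim\cD$ is rational. Hence so is $\HH_5^3$.
\end{proof}

\section{Rationality of $\HH_d^2$}

\noindent In this section $\dim E=3$. We use five points in place of seven, and treat the degrees $14$ and $7$ separately.

\begin{thm}\label{curves}
The space $\HH_d^2$ is rational for $d=7$ and for every $d\geq11$ prime to $3$.
\end{thm}

\begin{proof}
For five points in the plane, the hypotheses of Theorem~\ref{criterion} are automatic.

\begin{lem}\label{automatic}
If there is a concomitant of degree $d\geq9$ in five points, then $\HH_d^2$ is rational.
\end{lem}

\begin{proof}
We use the first fundamental theorem of invariant theory. If $E'=E$, then $\Phi$ is a combination of products of $(5d-1)/3$ brackets and one vector $l_i$. If $E'=E^*$, then $\Phi(y)$ is a combination of products of $(5d+1)/3$ brackets. In both cases each term has $\lceil5d/3\rceil$ factors. Each of $l_1$ and $l_2$ occurs in $d$ of them, so at least $\lfloor d/3\rfloor\geq3$ factors contain both. Thus the order is at least $3$.

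\medskip The variety $\Sigma(\Phi)$ is stable under the group $S_4\subset G$ permuting the points $l_1,\ldots,l_4$. This group fixes no point and no line. So $\Sigma(\Phi)$ is the whole plane or a curve of degree at least $2$.
\end{proof}

\begin{lem}\label{five}
There are concomitants in five points of degrees $5$, $7$, $16$, and $20$.
\end{lem}

\begin{proof}
The polynomials
$$J=[123][124][134][234],\qquad K=[125]^2[345]^2+[135]^2[245]^2+[145]^2[235]^2$$
are symmetric in $l_1,\ldots,l_4$. Let $\Phi_5$ be the sum of the five distinct images of $JK\,l_5$ under $S_5$. It has degree $5$ in each point. Specialize to
$$l_1=x_1,\quad l_2=x_2,\quad l_3=x_3,\quad l_4=-x_1-x_2-x_3,\quad l_5=ax_1+bx_2.$$
The terms in $l_3$ and $l_4$ vanish. The coefficients of $l_1$, $l_2$, $l_5$ are $2a^2b^2$ times $a-b$, $b-a$, $1$, respectively. Hence
\begin{equation}\label{special}
\Phi_5=2a^2b^2\bigl((2a-b)x_1+(2b-a)x_2\bigr)\neq0.
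\end{equation}

The form $r(y)=\sum_{\sigma\in S_5}[l_{\sigma1}l_{\sigma2}l_{\sigma3}]^2[l_{\sigma4}l_{\sigma5}\,y]^2$ is symmetric and of degree $2$ in each point. It is positive definite for general real points, so $\Psi_7=r(\Phi_5,\cdot)$ is nonzero.

\medskip Let $q(y)=l_1^2\wedge\cdots\wedge l_5^2\wedge y^2$ be the conic through the five points, and let $q^\vee:E^*\to E$ be its adjugate. Then $q^\vee$ is symmetric in the points, has degree $4$ in each, and is invertible in general. Put
$$\Psi_{16}=\Phi_5\wedge q^\vee(\Psi_7)\in\Lambda^2E\cong E^*,\qquad\Phi_{20}=q^\vee(\Psi_{16}).$$
It suffices to show that $\Psi_{16}\neq0$. Use the specialization above, with $(a,b)$ near $(1,1)$. The conic $q$ is then a pair of distinct lines meeting at $s=x_1+x_2$. So $\Psi_{16}$ is a nonzero multiple of $r(\Phi_5,s)\,\Phi_5\wedge s$.

\medskip At $a=b=1$ we have $\Phi_5=2s$. There $r(s,s)>0$, as the term $[235]^2[l_1l_4\,s]^2$ equals $1$. So $r(\Phi_5,s)\neq0$ nearby. By \eqref{special}, $\Phi_5\wedge s\neq0$ as soon as $a\neq b$.
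\end{proof}

The sum of the images of $([123][234][345][451][512])^2$ under $S_5$ is a symmetric invariant of degree $6$ in each point. It is positive at general real points. Multiplying by its powers, we obtain concomitants of degrees $5+6j$, $7+6j$, $16+6j$, and $20+6j$. By Lemma~\ref{automatic}, this proves the theorem for every $d\geq11$ other than $14$.

\medskip\textit{The case $d=14$.} Let $\cD=S^4\otimes(S^2)^*$ be the space of second-order operators with quartic coefficients. It has dimension $90$, and its elements map $S^{12}$, of dimension $91$, to $S^{14}$. By Euler's formula, it also contains the operators of order $0$ or $1$ that raise degrees by $2$. It has three irreducible summands, of dimensions $6$, $24$, and $60$. Their highest weight vectors act as nonzero multiples of
$$x_1^2,\qquad x_1^3\partial_3,\qquad x_1^4\partial_3^2,$$
with nullities $0$, $13$, and $25$.

\medskip We claim that for $1\leq c\leq25$, the operators of nullity at least $c$ have codimension at least $c$. By Lemma~\ref{nullity}, the first summand proves this for $c\leq6$, and the sum of the first two proves it for $c\geq14$. For the remaining values, choose $\Theta=\sum a_jx_j\partial_j$ with distinct eigenvalues on $S^{12}$. The operators $q_0+q_1\Theta+q_2\Theta^2$, with $q_i\in S^2$, form a space of dimension $18$ stable under the diagonal torus. Each weight vector is a monomial times a nonzero polynomial of degree at most $2$ in $\Theta$, so it has nullity at most $2$. This proves the claim for $3\leq c\leq18$.

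\medskip No nonzero operator has nullity above $25$. So the pairs $(u,D)$ with $D\neq0$ and $Du=0$ have dimension at most $90$. Apply Proposition~\ref{kernel} with $U=S^{12}$, $W=\cD$, and $V=(S^{14})^*$. We obtain a bundle $\cF$ of rank $30$ over $B=\PP(S^{12})$, on which $G$ acts generically freely.

\medskip The center of $\SL(E)$ acts on $\cF$ as it does on $E$. Hence $\Hom(E^{10},\cF)$ is $G$-linearized, and by Lemma~\ref{noname} it has an invariant section that is generically an isomorphism. Therefore
$$\HH_{14}^2\sim\bigl(B\times\PP(E^{10})\bigr)/G\sim\PP^{90}\times\PP(E^{10})/G\sim\PP^{90}\times\Gr(3,10).$$
The middle step is Lemma~\ref{noname} again, now with base $\PP(E^{10})$.

\medskip\textit{The case $d=7$.} We begin with the Pfaffian description of septics, which Ranestad and Schreyer used to write them as sums of powers \cite{RS}. Let $W$ have dimension $5$.

\begin{lem}\label{pfaffian}
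There is a $G$-equivariant birational map from $(\Lambda^2W\otimes S^2)/\GL(W)$ to $\PP((S^7)^*)$.
\end{lem}

\begin{proof}
Let $A$ be a general skew $5\times5$ matrix of quadrics. Its five Pfaffians of order $4$ form a vector $p$ of quartics with no common zero in the plane. By the theorem of Buchsbaum and Eisenbud \cite{BE}, they generate a Gorenstein ideal in the polynomial ring $S$, with minimal resolution
$$0\to S(-10)\xrightarrow{p}S(-6)^5\xrightarrow{A}S(-4)^5\xrightarrow{p^t}S.$$
The socle of the quotient has degree $7$. By Macaulay duality, such an ideal determines, and is determined by, a point of $\PP((S^7)^*)$.

\medskip Suppose that $A'$ gives the same ideal. After acting by $\GL(W)$, we may assume that its Pfaffian vector is proportional to $p$. The columns of $A$ and of $A'$ are then bases of the same space of syzygies, so $A'=Ah$ for a constant matrix $h$. Now $A'p=0$ gives $hp\in\CC p$, by exactness. The entries of $p$ are linearly independent, so $h$ is scalar. Thus the fibers of the map are $\GL(W)$-orbits. Its image has dimension at least $60-25=35$, so it is dominant.
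\end{proof}

The coefficients of $A$ span a six-dimensional subspace $N\subset\Lambda^2W$. We use the following known facts \cite{WY,SB89}. The group $\PGL(W)$ has a dense orbit on $\Gr(6,\Lambda^2W)$, with stabilizer $S_5$. This is the automorphism group of the quintic del Pezzo surface $\PP(N)\cap\Gr(2,W)$, and it acts on $\PP(N)$ through its irreducible representation of dimension $6$. With $\Gamma=S_5\times G$, it follows that
$$\HH_7^2\sim\PP(N\otimes S^2)/\Gamma.$$
Under $A_5$, the space $N$ is a sum $N_1\oplus N_2$ of two irreducible representations of dimension $3$, which odd permutations exchange. So a septic gives two nets of conics. The next lemma is the classical fact that a general net of conics consists of the polars of a cubic \cite{Dol}.

\begin{lem}\label{polar}
The space $N_i\otimes S^2$ is naturally birational to the bundle of rank $10$ over $\PP\Isom(N_i,E)$ whose fiber at $h$ is $\{a:(h\otimes1)a\in S^3\}$.
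\end{lem}

\begin{proof}
Both spaces have dimension $18$. For fixed $a$, the condition $(h\otimes1)a\in S^3\subset E\otimes S^2$ is linear in $h$. It therefore suffices to find one $a$ whose solutions are exactly the multiples of an isomorphism. Identify $N_i$ with $E$ and let $a=x_1x_2x_3$. A solution gives a cubic all of whose partial derivatives lie in the span of $x_2x_3$, $x_1x_3$, and $x_1x_2$. Such a cubic is a multiple of $a$, so $h$ is scalar.
\end{proof}

Thus $N\otimes S^2$ is birational to a bundle $\cF$ of rank $20$ over
$$B=\PP\Isom(N_1,E)\times\PP\Isom(N_2,E).$$
The group $G$ acts freely on $B$, with quotient $\PP\Isom(N_1,N_2)$. The action of $A_5$ on this quotient is nontrivial, so that of $S_5$ is faithful. Hence $\Gamma$ acts generically freely on $B$.

\medskip A scalar $\zeta\in\SL(E)$ acts by $\zeta^2$ on $\cF$ and on $\cO(-1,-1)$, and by $\zeta$ on $\mathcal G=\cO(-1,0)\oplus\cO(0,-1)$. So $\cF\otimes\cO(1,1)$ and $\mathcal G\otimes\cO(-1,-1)$ are $\Gamma$-linearized. The total space of $\mathcal G$ is birational to $\Hom(N,E)$, and $\PP\Hom(N,E)/G\sim\Gr(3,N)$. Lemma~\ref{noname} now gives
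$$\HH_7^2\sim B/\Gamma\times\PP^{19},\qquad\Gr(3,N)/S_5\sim B/\Gamma\times\PP^1.$$
In particular, $\HH_7^2\sim\Gr(3,N)/S_5\times\Aff^{18}$.

\medskip Finally, let $S_5$ permute the coordinates of $\CC^5$. It acts faithfully on both $\CC^5$ and $\Gr(3,N)$. Applying Lemma~\ref{noname} with each of them as base, we obtain
$$\Gr(3,N)/S_5\times\Aff^5\sim\bigl(\Gr(3,N)\times\CC^5\bigr)/S_5\sim\Gr(3,6)\times\CC^5/S_5.$$
The last space is rational by the theorem on symmetric functions, and so $\HH_7^2$ is rational.
\end{proof}

\medskip Together with \cite{BBK}, Theorem~\ref{curves} shows that $\HH_d^2$ is rational except possibly for $d=6$, $8$, $12$, $15$, $18$, $24$, and $48$. Two different difficulties stand in the way of going further. When $d$ and $n+1$ have a common factor, some nontrivial scalar in $\SL(E)$ acts trivially on $S^d$. There are then no concomitants at all, and Theorem~\ref{criterion} says nothing. Octics do not have this defect, but our concomitants in their residue class modulo $6$ begin in degree $20$. We have not found a matrix for them to which Proposition~\ref{kernel} applies.

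\end{document}
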